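\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{\bf\Large Linear differential equations with holonomic coefficients, Ritt's theorems, and quotients of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

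\begin{abstract}
We study the equation
\[
 A_nf^{(n)}+A_{n-1}f^{(n-1)}+\cdots+A_0f=0,
\]
where the $A_j$ are entire solutions of linear differential equations with
polynomial coefficients and linear exponential parts at infinity. Exponential
sums, Bessel functions and Siegel's $E$-functions are such coefficients. We
prove that every entire solution of exponential type satisfies a linear
differential equation with polynomial coefficients. In particular, a
transcendental solution of this kind has completely regular growth. It follows
that Ritt's theorems on quotients and algebraic combinations of exponential
sums extend to this class, and that an entire quotient of two $E$-functions is
an $E$-function, as conjectured by Jossen. The proof combines a dimension count
in half-planes with the action of exponential tori in the differential Galois
group. We also show that, apart from a set of density zero, the common zeros of
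two functions of the class come from a common holonomic factor.

\bigskip
\noindent
\textbf{Keywords:} Linear differential equations, holonomic functions,
completely regular growth, Ritt's theorem, $E$-functions.

\medskip
\noindent
\textbf{2020 MSC:} Primary 34M10; Secondary 30D15, 34M15, 34M40, 11J91.
\end{abstract}

\section{Introduction}
Solutions of linear differential equations with polynomial coefficients have a
very rigid asymptotic structure. A recurring question is how much of it remains
when the coefficients are transcendental. The survey of Heittokangas, Ishizaki,
Tohge and Wen \cite{HITW} describes this question together with the division
theory of exponential polynomials.

\bigskip
A function is \emph{holonomic} if it satisfies a nontrivial linear differential
equation with polynomial coefficients. At infinity, such an equation has a basis
of formal solutions
\[
 e^{q(z)}z^{\alpha}\sum_{j=0}^{m}\widehat u_j(z^{-1/p})(\log z)^j,
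\]
where $\alpha\in\C$, the $\widehat u_j$ are formal power series, and $q$ is a
polynomial in $z^{1/p}$ without constant term. The $q$ are the
\emph{exponential parts} of the equation. Let $\rho$ be a positive rational
number. We call the equation \emph{pure of order $\rho$} if each exponential
part has the form $\lambda z^\rho$, where $\lambda\in\C$ may be zero. We write
$\cH_\rho$ for the set of all entire solutions of such equations.

Direct sums and tensor products of pure equations are pure, so $\cH_\rho$ is a
differential ring. Its members satisfy $\log M(r,f)=O(r^\rho)$. The ring
$\cH_1$ contains the exponential sums $\sum P_j(z)e^{\lambda_jz}$ with
polynomial multipliers, the functions $z^{-\alpha}J_\alpha(z)$ and
${}_1F_1(a;b;z)$ with complex parameters, and all $E$-functions. The Airy
function lies in $\cH_{3/2}$, and the error function lies in $\cH_2$.

\bigskip
Petrenko \cite{Petrenko} and Steinmetz \cite{Steinmetz} showed that a
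transcendental entire holonomic function has completely regular growth
(\textit{c.r.g.}) in the sense of \cite[Chapter III]{Levin}. Gol'dberg and
Ostrovski\u{\i} asked whether finite order solutions of
\begin{equation}\label{eq.basic}
 A_nf^{(n)}+A_{n-1}f^{(n-1)}+\cdots+A_0f=0
\end{equation}
inherit \textit{c.r.g.}\ from the coefficients when $A_n\equiv1$. Bergweiler
\cite{Bergweiler} found a counterexample. Li \cite{Li} obtained a positive
answer for exponential polynomial coefficients, and for coefficients with
sectorial Laurent--Puiseux expansions. His method gives the growth along rays
but does not identify the solutions. Li, Wang and Wen \cite{LWW} identified them
as exponential sums when the coefficients have rational frequencies and constant
multipliers. These results suggest a structural question.

\bigskip
\noindent
\emph{If the coefficients of \eqref{eq.basic} are holonomic, and a solution
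grows no faster than the coefficients, is that solution holonomic?}

\bigskip
The question contains a classical division problem, because a quotient $f/g$
satisfies a first order equation whose coefficients are polynomials in
$f,g,f',g'$. Ritt \cite{RittZeros,RittAlg} proved that an entire quotient of
exponential sums with constant multipliers is again such a sum, and that the same
holds for an entire function algebraic over them. Shields \cite{Shields} allowed
the quotient to have $o(r)$ poles in $|z|\le r$. Berenstein and Dostal \cite{BD}
treated polynomial multipliers. The analogue for $E$-functions is the first part
of a conjecture of Jossen. It is recorded by Fischler and Rivoal \cite{FR}, who
proved a special case.

\bigskip
\noindent
\textbf{(Jossen)} \emph{If $f$ and $g$ are $E$-functions and $f/g$ is entire,
then $f/g$ is an $E$-function.}

\bigskip
Here an \emph{$E$-function} is a series $\sum a_nz^n/n!$ with
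$a_n\in\overline\Q$ that satisfies a linear differential equation over
$\overline\Q(z)$, and for which the conjugates of $a_n$ and a common denominator
of $a_0,\ldots,a_n$ are bounded by $C^{n+1}$ for some $C$. We answer the question
for coefficients in $\cH_\rho$ and deduce this statement. The notation
$T,m,\overline N$ is that of Nevanlinna theory.

\begin{theorem}\label{Thm.main}
Let $A_0,\ldots,A_n\in\cH_\rho$ with $A_n\not\equiv0$. Every entire solution of
\eqref{eq.basic} with $\log M(r,f)=O(r^\rho)$ is holonomic. More generally, so is
every meromorphic solution with
\begin{equation}\label{eq.growth}
 T(r,f)=O(r^\rho),\qquad \overline N(r,f)=o(r^\rho).
\end{equation}
\end{theorem}

\begin{theorem}\label{Thm.E}
Let $f$ and $g\not\equiv0$ be $E$-functions. If $f/g$ is entire, then it is an
$E$-function. If $f/g$ has $o(r)$ distinct poles in $|z|\le r$, then $pf/g$ is an
$E$-function for some nonzero $p\in\overline\Q[z]$.
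\end{theorem}

Neither purity nor \eqref{eq.growth} can be omitted from Theorem \ref{Thm.main};
see Section \ref{Sec.examples}. The theorem says nothing about solutions of order
greater than $\rho$, so it does not contain the theorem of \cite{Li}. We do not
know whether all finite order solutions are holonomic when $A_n\equiv1$.

\bigskip
\noindent\textit{Outline of the proof of Theorem \ref{Thm.main}.}
Suppose that $\rho=1$. In a closed half-plane, each coefficient is an exponential
sum whose multipliers have polynomial growth. The multipliers change with the
half-plane because of the Stokes phenomenon.

We first work in one half-plane. By Carleman's formula, the growth rates of a
nonzero function on the two boundary rays have a nonnegative sum. We apply this
to all combinations of $f,f',f'',\ldots$ with exponential sum coefficients. A
dimension count then shows that $f$ satisfies an equation involving only the
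multipliers and no exponentials.

This equation is invariant under a torus in the differential Galois group of the
coefficients. The tori of two opposite half-planes, together with the subgroup
that fixes all meromorphic functions, generate the whole group. We use this to
bound the poles and the degrees of the coefficients that express $f^{(j)}$ through
lower derivatives, uniformly in $j$. The derivatives of $f$ therefore span a
finite-dimensional space over $\C(z)$.

The use of a basis adapted to two filtrations, and the count in Lemma
\ref{lem.narrow}, follow ideas of Corvaja and Zannier \cite{CZ1,CZ2}. Lemma
\ref{lem.generation} is a variant of Ramis's density theorem
\cite{MR}, \cite[Chapter 8]{PS}.

\bigskip
Section 2 contains the analytic and algebraic tools. Section 3 states the
sectorial and global results, with consequences and examples, and Section 4
proves them. Section 5 extends the division theorem to common zeros.

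\section{Basic concepts and lemmas}
In this section $\rho$ is a positive integer. The case of rational $\rho$ is
reduced to this one in Section \ref{Sec.proof.main}.

\subsection{Growth in sectors}
On the Riemann surface of the logarithm, put
\[
 \Sigma(\theta)=\{z:\ |z|\ge r_0,\ \theta\le\arg z\le\theta+\pi/\rho\}.
\]
The radius $r_0$ is increased whenever necessary. We write
$h_\varphi(\theta)=\limsup_{r\to\infty}r^{-\rho}\log|\varphi(re^{i\theta})|$.

\begin{lemma}\label{lem.carleman}
Let $\varphi\not\equiv0$ be holomorphic in $\Sigma(\theta)$, with
$\log^+|\varphi(z)|=O(|z|^\rho)$. Then
$h_\varphi(\theta)+h_\varphi(\theta+\pi/\rho)\ge0$.
\end{lemma}
\begin{proof}
Regard $\varphi$ as a function of $(e^{-i\theta}z)^\rho$ in the upper half-plane.
By Carleman's formula \cite[Chapter V]{Levin}, for a fixed large $t_0$ the sum
\[
 \frac1{2\pi}\int_{t_0}^r\Bigl(\frac1{t^2}-\frac1{r^2}\Bigr)
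 \log|\varphi(t)\varphi(-t)|\,dt
 +\frac1{\pi r}\int_0^\pi\log|\varphi(re^{i\psi})|\sin\psi\,d\psi
\]
is bounded below. Its second term is bounded above. If the assertion failed,
then $\log|\varphi(t)\varphi(-t)|\le-ct$ for some $c>0$ and all large $t$, and
the first term would tend to $-\infty$.
\end{proof}

\begin{lemma}\label{lem.wide}
Let $\mathsf Y'=\mathsf A(z)\mathsf Y$ be a rational system with exponential
parts $\lambda_1z^\rho,\ldots,\lambda_Nz^\rho$, and put
$\mathsf Q=\operatorname{diag}(\lambda_jz^\rho)$. For all but countably many
$\theta$, there is a fundamental matrix $\mathsf B(z)e^{\mathsf Q(z)}$ such that
$\mathsf B$ and $\mathsf B^{-1}$ have polynomial growth in $\Sigma(\theta)$.
\end{lemma}
This is the classical summability theorem for systems with a single level; see
\cite[Chapter 8]{Balser} or \cite[Chapter 7]{PS}. Indeed, there is a formal
fundamental matrix $\widehat{\mathsf F}(z)z^{\mathsf L}e^{\mathsf Q}$, where
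$\widehat{\mathsf F}$ is an invertible matrix of Laurent series in $1/z$ and the
constant matrix $\mathsf L$ commutes with $\mathsf Q$. The series
$\widehat{\mathsf F}$ is $\rho$-summable in all directions outside a discrete
set. Each sum $\mathsf F$ is asymptotic to $\widehat{\mathsf F}$ in a sector of
opening greater than $\pi/\rho$ about its direction, and
$\mathsf B=\mathsf Fz^{\mathsf L}$.

\begin{lemma}\label{lem.multiplier}
Let $f\not\equiv0$ be meromorphic in $\C$ and satisfy \eqref{eq.growth}. There is
$\tau\ge0$ with the following property. For every $J$ there is an entire function
$u_J\not\equiv0$ such that $u_Jf^{(j)}$ is entire and $O(\exp(\tau|z|^\rho))$ for
$0\le j\le J$.
\end{lemma}
\begin{proof}
Let $(a_l)$ be a sequence of nonzero points with counting function
$n(t)=O(t^\rho)$. On $|z|=r$ we have
\[
 \log\Bigl|\prod_l\bigl(1-(z/a_l)^{\rho+1}\bigr)\Bigr|
 \le(\rho+1)r^{\rho+1}\int_0^\infty\frac{n(t)\,dt}{t(t^{\rho+1}+r^{\rho+1})}.
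\]
The right-hand side is $O(r^\rho)$, and it is $o(r^\rho)$ if $n(t)=o(t^\rho)$.
Let $g_1$ be this product over the poles of $f$ with multiplicities, and let
$g_2$ be the product over the distinct poles. Include powers of $z$ if $0$ is a
pole. Put $u_J=g_1g_2^J$. For $j\le J$ the function $u_Jf^{(j)}$ is entire, and
the lemma on the logarithmic derivative gives
$m(r,u_Jf^{(j)})\le m(r,g_1f)+o(r^\rho)$. Since $m(r,g_1f)=O(r^\rho)$ and
$\log M(r,\cdot)\le3m(2r,\cdot)$, we can choose $\tau$ independently of $J$.
\end{proof}

\subsection{The Picard--Vessiot ring and its tori}\label{Sec.PV}
Fix a system as in Lemma \ref{lem.wide}. After adjoining first order equations,
we may assume that $1$ is one of the $\lambda_j$ and that every
$e^{\lambda_jz^\rho}$ is a component of a solution. Let $\Lambda\cong\Z^d$,
$d\ge1$, be the additive group generated by the $\lambda_j$, and write
\[
 y^\lambda=\exp(\lambda z^\rho),\qquad\lambda\in\Lambda.
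\]
All functions are regarded as meromorphic functions on the universal cover of a
region $|z|>r_0$ free of singularities, and $\partial=d/dz$.

Put $k=\C(z)$. Let $\cP$ be the $k$-algebra generated by the entries of a
fundamental matrix and the inverse of its determinant. Let $\cK$ be its quotient
field, and let $G$ be the group of differential automorphisms of $\cK$ over $k$.
Let $\cM$ be the field of functions meromorphic in $\C$. We use the following
standard facts \cite[Chapter 1]{PS}.
\begin{enumerate}
\item[(G1)] $G$ is a linear algebraic group, and $G$ is its only closed subgroup
with fixed field $k$. The ring $\cP$ consists of the holonomic elements of $\cK$,
and it is a union of finite-dimensional algebraic representations of $G$.
\item[(G2)] $\operatorname{Spec}\cP$ is a $G$-torsor over $k$. Thus $\cP$ is a
regular Noetherian domain, and its only $G$-stable ideals are $0$ and $\cP$.
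\item[(G3)] The restrictions to $\cK$ of the differential automorphisms of
$\cM\cK$ over $\cM$ form a closed subgroup $H\subset G$, with fixed field
$\cK\cap\cM$.
\end{enumerate}

Call $\theta$ \emph{admissible} if $\lambda\mapsto\Re(\lambda e^{i\rho\theta})$
is injective on $\Lambda$ and Lemma \ref{lem.wide} applies to each of the sectors
\[
 \Sigma_\nu=\Sigma(\theta_\nu),\qquad\theta_\nu=\theta+\nu\pi/\rho,\qquad
 0\le\nu<2\rho.
\]
Only countably many $\theta$ are not admissible. Fix an admissible $\theta$, and
let $\mathsf B_\nu e^{\mathsf Q}$ be the fundamental matrix for $\Sigma_\nu$. Let
$\cP_\nu\subset\cP$ be the $k$-algebra generated by the entries of
$\mathsf B_\nu$ and by $1/\det\mathsf B_\nu$. It is a differential ring, since
$\mathsf B_\nu'=\mathsf A\mathsf B_\nu-\mathsf B_\nu\mathsf Q'$. Its elements
have polynomial growth in $\Sigma_\nu$.

\begin{lemma}\label{lem.grading}
We have $\cP=\bigoplus_{\lambda\in\Lambda}\cP_\nu y^\lambda$. If
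$0\ne a\in\cP_\nu$, then $h_a$ vanishes on both boundary rays of $\Sigma_\nu$.
\end{lemma}
\begin{proof}
The second assertion follows from Lemma \ref{lem.carleman}, since $h_a\le0$ on
both rays. The spaces $\cP_\nu y^\lambda$ span $\cP$. Suppose that
$\sum a_\lambda y^\lambda=0$ with nonzero $a_\lambda\in\cP_\nu$. Choose $\lambda$
with $\Re(\lambda e^{i\rho\theta_\nu})$ maximal. Then $h_{a_\lambda}(\theta_\nu)<0$,
a contradiction.
\end{proof}

Let $F_\nu$ be the quotient field of $\cP_\nu$. Then
$R_\nu=\bigoplus_\lambda F_\nu y^\lambda$ is a ring of Laurent polynomials in $d$
variables over $F_\nu$. It is a localization of $\cP$, with quotient field $\cK$.

A homomorphism $t:\Lambda\to\C^*$ acts on $\cP$ by
$ay^\lambda\mapsto t(\lambda)ay^\lambda$, $a\in\cP_\nu$. These differential
automorphisms form a torus $T_\nu\subset G$ that fixes $F_\nu$. The
\emph{$T_\nu$-weights} of an element of $\cP$ are the $\lambda$ occurring in its
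decomposition. A torus is a divisible group, so \emph{every action of $T_\nu$ on
a finite set is trivial}.

\begin{lemma}\label{lem.generation}
The group $G$ is generated by $H$ and the $T_\nu$. There are tori
$S_1,\ldots,S_m$, each conjugate to some $T_\nu$, such that $G=S_1\cdots S_mH$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the group generated by $H$ and the $T_\nu$, and let $U$ be the
group generated by the $\Gamma$-conjugates of the $T_\nu$. By
\cite[Proposition 2.2]{Borel}, $U$ is closed and is a product $S_1\cdots S_m$ of
such conjugates. Since $H$ normalizes $U$, the group $\Gamma=UH$ is closed. By
(G1), it remains to show that every $u\in\cK^*$ fixed by $\Gamma$ is rational.

The nonzero ideal $\{b\in\cP:bu\in\cP\}$ is $\Gamma$-stable. Hence it contains a
nonzero finite-dimensional $\Gamma$-stable space, with $\C$-basis
$b_1,\ldots,b_s$. Let $b$ be the Wronskian of the $b_i$. Then $a=u^sb$ is the
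Wronskian of the $ub_i$. Thus $a,b\in\cP\setminus\{0\}$, and $\Gamma$ multiplies
them by the same character. In particular,
$a,b\in\cP_\nu y^{\mu_\nu}$ for some $\mu_\nu\in\Lambda$, and
$a'/a,\,b'/b\in\cM$ by (G3).

On the common ray of $\Sigma_{\nu-1}$ and $\Sigma_\nu$, Lemma \ref{lem.grading}
gives
\[
 \Re(\mu_{\nu-1}e^{i\rho\theta_\nu})=h_b(\theta_\nu)
 =\Re(\mu_\nu e^{i\rho\theta_\nu}).
\]
So all the $\mu_\nu$ equal one $\mu$. The functions $ay^{-\mu}$ and $by^{-\mu}$
therefore have polynomial growth for $\theta\le\arg z\le\theta+2\pi$. Their
logarithmic derivatives are single-valued, so each is a complex power of $z$
times a function meromorphic at infinity. Consequently $u^s=a/b$ has polynomial
growth. Since $u\in\cM$, it is rational.
\end{proof}

\subsection{Degree functions}
Fix $\nu$ and write $F=F_\nu$, $R=R_\nu$. For an injective homomorphism
$\ell:\Lambda\to\R$, put
\[
 v_\ell\Bigl(\sum a_\lambda y^\lambda\Bigr)=\max\{\ell(\lambda):a_\lambda\ne0\},
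 \qquad v_\ell(0)=-\infty,
\]
and extend $v_\ell$ to $\cK$ by $v_\ell(a/b)=v_\ell(a)-v_\ell(b)$. Then
\[
 v_\ell(ab)=v_\ell(a)+v_\ell(b),\quad
 v_\ell(a+b)\le\max\{v_\ell(a),v_\ell(b)\},\quad
 v_\ell(a')\le v_\ell(a).
\]
Every nonzero $b\in R$ can be written as
\begin{equation}\label{eq.leading}
 b=ay^\mu(1-\eta),\qquad a\in F^*,\quad\eta\in R,\quad v_\ell(\eta)<0.
\end{equation}
We call $ay^\mu$ its \emph{leading monomial}. The leading monomial of a quotient
is the quotient of the leading monomials. By the geometric series, $R$ is dense
in $\cK$: for $c\in\cK$ there are $b\in R$ with $v_\ell(c-b)$ arbitrarily
negative.

The \emph{width} of $b\in\cK^*$ is $w_\ell(b)=v_\ell(b)+v_{-\ell}(b)$. It is
additive on products, and it is positive on nonzero nonunits of $R$.

We shall use two facts from linear algebra. A finite-dimensional space with two
filtrations has a basis adapted to both \cite{CZ1}. Also, if a filtration
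consists of the sublevel sets of a function $s$, then an adapted basis minimizes
the sum of the values of $s$ among all bases.

\begin{lemma}\label{lem.narrow}
Let $\mathfrak b$ be an ideal of $R$ contained in no prime of height one. For
every $\varepsilon>0$ it contains an element $\chi\ne0$ with
$w_\ell(\chi)<\varepsilon$.
\end{lemma}
\begin{proof}
If $d=1$, then $\mathfrak b=R$. Let $d\ge2$, and write
$R=F[y_1^{\pm1},\ldots,y_d^{\pm1}]$. The quotient of $F[y_1,\ldots,y_d]$ by its
intersection with $\mathfrak b$ has dimension at most $d-2$. Hence the space $W$
of polynomials of degree at most $N$ in $\mathfrak b$ has codimension
$O(N^{d-2})$ among all polynomials of that degree.

Take a basis of $W$ adapted to $v_\ell$ and $v_{-\ell}$. For either function, the
leading exponents of the basis elements are distinct. They therefore comprise all
but $O(N^{d-2})$ of the exponents of degree at most $N$. Since $\ell=O(N)$ on these
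exponents, the sum of the widths is $O(N^{d-1})$. As $\dim W\sim N^d/d!$, some
basis element has width $O(1/N)$.
\end{proof}

A \emph{differential module} is a left $\cK[\partial]$-module of finite dimension
over $\cK$. We call it \emph{$v_\ell$-bounded} if, for each of its elements $x$,
the function $v_\ell$ is bounded above on the coordinates of
$x,\partial x,\partial^2x,\ldots$ in a fixed basis. The next lemma is a version of
Fuchs's criterion.

\begin{lemma}\label{lem.fuchs}
Write $v=v_\ell$. Let $x\ne0$ be an element of a differential module, with minimal
equation $\partial^nx+\sum_{i<n}c_i\partial^ix=0$, and write
$\partial^jx=\sum_{i<n}b_{j,i}\partial^ix$.
\begin{enumerate}
\item If the $v(b_{j,i})$ are bounded above, then all $v(c_i)\le0$.
\item If all $v(c_i)\le0$, then all $v(b_{j,i})\le0$, and $\cK[\partial]x$ is
$v$-bounded.
\item A differential module is $v$-bounded if and only if all its composition
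factors are.
\end{enumerate}
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{eq.recursion}
 b_{j+1,i}=b_{j,i}'+b_{j,i-1}-c_ib_{j,n-1},\qquad b_{j,-1}=0.
\end{equation}
This recursion and Leibniz's rule prove the second assertion.

Suppose that $\kappa=\max_iv(c_i)/(n-i)>0$. Let $\bar c_i$ be the leading monomial
of $c_i$ if $v(c_i)=(n-i)\kappa$, and let $\bar c_i=0$ otherwise. Let
$\sum_ir_{j,i}X^i$ be the remainder of $X^j$ modulo $X^n+\sum\bar c_iX^i$. Each
$r_{j,i}$ is zero or a monomial with $v(r_{j,i})=(j-i)\kappa$. By
\eqref{eq.recursion} and induction, $v(b_{j,i}-r_{j,i})<(j-i)\kappa$. The
remainder is never zero, because some $\bar c_i$ is nonzero. Thus the $v(b_{j,i})$
are unbounded, which proves the first assertion.

Boundedness passes to submodules and quotients. Conversely, suppose that $N'$ and
$N/N'$ are $v$-bounded, and let $x\in N\setminus N'$. The minimal monic operator
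$L$ of $x$ modulo $N'$ has coefficients with $v\le0$, by the first assertion. So
do the quotient $Q_j$ and the remainder $Q_j^*$ in $\partial^j=Q_jL+Q_j^*$. Since
$Lx\in N'$, the elements $\partial^jx=Q_j(Lx)+Q_j^*x$ have bounded coordinates.
\end{proof}

\section{Sectorial and global equations}
\subsection{Elimination of the exponentials}\label{Sec.setup}
We keep the notation of Section \ref{Sec.PV}. Let $f\in\cM\setminus\{0\}$ satisfy
\eqref{eq.growth} and a nontrivial linear differential equation with coefficients
in $\cK$. Let
\[
 L=\partial^n+c_{n-1}\partial^{n-1}+\cdots+c_0
\]
be its minimal monic operator over $\cK$. There are unique $b_{j,i}\in\cK$ with
\begin{equation}\label{eq.coordinates}
 f^{(j)}=\sum_{i=0}^{n-1}b_{j,i}f^{(i)},\qquad j\ge0.
\end{equation}
By uniqueness and (G3), the group $H$ fixes all $c_i$ and $b_{j,i}$.

\begin{proposition}\label{prop.sector}
For each $\nu$, the $b_{j,i}$ span a finite-dimensional space over $F_\nu$. In
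particular, $f$ is annihilated by a monic operator $L_\nu\in F_\nu[\partial]$.
\end{proposition}

The coefficients of $L_\nu$ are quotients of functions of polynomial growth in
$\Sigma_\nu$. In general they are not rational, and they depend on $\nu$. The next
theorem removes this dependence.

\begin{theorem}\label{Thm.global}
The $b_{j,i}$ span a finite-dimensional space over $\C(z)$. In particular, $f$ is
holonomic.
\end{theorem}

\subsection{Regular growth, quotients and roots}
In this subsection $\rho$ is again any positive rational number. Theorem
\ref{Thm.main} and the theorem of Petrenko and Steinmetz give the following.

\begin{corollary}
Let the coefficients of \eqref{eq.basic} lie in $\cH_\rho$, with
$A_n\not\equiv0$. Every transcendental entire solution with
$\log M(r,f)=O(r^\rho)$ has completely regular growth.
\end{corollary}

Logarithms and nonreal powers of $z$ may occur in the expansions of these
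coefficients. Such terms are outside the Laurent--Puiseux condition of \cite{Li}.
The next statement extends the theorems of Ritt and Shields.

\begin{corollary}\label{cor.ritt}
Let $f$ be meromorphic in $\C$ and algebraic over the quotient field of
$\cH_\rho$. If $\overline N(r,f)=o(r^\rho)$, then $f$ is holonomic, and so has only
finitely many poles. In particular:
\begin{enumerate}
\item an entire quotient of two members of $\cH_\rho$ is holonomic;
\item if all zeros of a nonzero $g\in\cH_\rho$ have multiplicity divisible by $m$,
then $g$ is the $m$-th power of an entire holonomic function.
\end{enumerate}
\end{corollary}

\subsection{The hypotheses}\label{Sec.examples}
The function $1/\cos z$ shows that $o(r^\rho)$ cannot be replaced by $O(r^\rho)$ in
the condition on the poles. The other hypotheses are also needed.

\begin{example}
The function $f(z)=\exp\int_0^z\pi t^2\cot\pi t\,dt$ is entire of order three and
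solves
\[
 \sin(\pi z)f'-\pi z^2\cos(\pi z)f=0.
\]
It has a zero of multiplicity $l^2$ at each integer $l\ne0$. The zeros of a nonzero
holonomic function have bounded multiplicities, so $f$ is not holonomic.
\end{example}

\begin{example}
The entire functions $\sin\pi z$ and $\sin(\pi\sqrt z)/\sqrt z$ are holonomic and
of exponential type, but the second has exponential parts $\pm i\pi\sqrt z$. Their
quotient $h$ is entire and of exponential type. With $Y=e^{i\pi z^2}$, we have
\[
 h(z^2)=\frac{z(Y-Y^{-1})}{2i\sin\pi z}.
\]
Since $Y$ is transcendental over $\C(z,e^{i\pi z})$, a linear equation over $\C(z)$
for $h(z^2)$ would also be satisfied by $zY/\sin\pi z$. That function has infinitely
many poles. Hence $h$ is not holonomic.
\end{example}

\section{Proofs}
\subsection{Proof of Proposition \ref{prop.sector}}
Write $F=F_\nu$ and $R=R_\nu$. Put
\[
 \ell(\lambda)=\Re(\lambda e^{i\rho\theta_\nu}),\qquad v_\pm=v_{\pm\ell},\qquad
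 w=v_++v_-.
\]
On the two boundary rays of $\Sigma_\nu$ we have
$|y^\lambda|=\exp(\pm\ell(\lambda)r^\rho)$. Let $M$ be the $R$-module and $V$ the
$\cK$-space spanned by all the $f^{(j)}$. The functions $e_i=f^{(i)}$, $0\le i<n$,
form a basis of $V$. Let $V_i$ be the span of $e_0,\ldots,e_i$, and let $V_{-1}=0$.

\medskip
\noindent\textit{Step 1: two norms.}
For $\varphi\in M$, define
\[
 s_\pm(\varphi)=\inf\Bigl\{\max_jv_\pm(a_j):\
 \varphi=\sum_{j\ge0}a_jf^{(j)},\ a_j\in R\Bigr\},
\]
where the sums are finite. Then $s_\pm(f^{(j)})\le0$ for all $j$, and
\[
 s_\pm(\varphi+\psi)\le\max\{s_\pm(\varphi),s_\pm(\psi)\}.
\]

Let $\tau$ be given by Lemma \ref{lem.multiplier}. We claim that
\begin{equation}\label{eq.two.rays}
 s_+(\varphi)+s_-(\varphi)\ge-2\tau,\qquad\varphi\in M\setminus\{0\}.
\end{equation}
Take two representations $\varphi=\sum_{j\le J}a_j^\pm f^{(j)}$. Choose
$a\in\cP_\nu\setminus\{0\}$ such that all $aa_j^\pm$ lie in $\cP$. The function
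$au_J\varphi$ satisfies the hypotheses of Lemma \ref{lem.carleman} in $\Sigma_\nu$.
Its indicator on the two boundary rays is at most $\tau+\max_jv_\pm(a_j^\pm)$. This
proves \eqref{eq.two.rays}. In particular, $s_\pm(\varphi)$ is finite for
$\varphi\ne0$.

For nonzero $b\in R$ we have
\begin{equation}\label{eq.homogeneous}
 s_\pm(b\varphi)=v_\pm(b)+s_\pm(\varphi).
\end{equation}
The inequality $\le$ is immediate. For the converse, write $b$ as in
\eqref{eq.leading} for $v_\pm$. Then $\varphi=a^{-1}y^{-\mu}(b\varphi)+\eta\varphi$,
and $s_\pm(\eta\varphi)<s_\pm(\varphi)$ when $\varphi\ne0$. Hence
$s_\pm(\varphi)\le s_\pm(b\varphi)-v_\pm(b)$. It follows that $s_\pm$ extends to $V$,
with \eqref{eq.homogeneous} valid for all $b\in\cK^*$.

\medskip
\noindent\textit{Step 2: triangular bases.}
Let $\varphi_0,\ldots,\varphi_{n-1}\in M$ be linearly independent over $R$, and let
$\psi_i^\pm\in\varphi_i+\sum_{j<i}R\varphi_j$. We show that
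\begin{equation}\label{eq.minkowski}
 \sum_{i=0}^{n-1}\bigl(s_+(\psi_i^+)+s_-(\psi_i^-)\bigr)\ge-2\tau n.
\end{equation}
Identify $\Lambda$ with $\Z^d$. Let $c$ bound the maximum norms of all exponents in
the coefficients that express the $\psi_i^\pm$ through the $\varphi_j$. For large
$N$, let $B_i\subset\Lambda$ be the set of points of maximum norm at most
$N+(n-i)c$. Let $W$ be the $F$-space with basis
\[
 \{y^\mu\varphi_i:\ 0\le i<n,\ \mu\in B_i\}.
\]
By the choice of $c$ and by triangularity, both $\{y^\mu\psi_i^+\}$ and
$\{y^\mu\psi_i^-\}$, with the same index set, are bases of $W$.

The sublevel sets of $s_+$ and of $s_-$ are $F$-subspaces. Let $(\chi_l)$ be a basis
of $W$ adapted to both filtrations. Using \eqref{eq.two.rays} and the minimizing
property of adapted bases, we obtain
\begin{align*}
 -2\tau\sum_i|B_i|
 &\le\sum_ls_+(\chi_l)+\sum_ls_-(\chi_l)\\
 &\le\sum_i\sum_{\mu\in B_i}
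   \bigl(\ell(\mu)+s_+(\psi_i^+)-\ell(\mu)+s_-(\psi_i^-)\bigr).
\end{align*}
The terms $\ell(\mu)$ cancel. Since $|B_i|\sim(2N)^d$ for each $i$, letting
$N\to\infty$ gives \eqref{eq.minkowski}.

Now put
\[
 \sigma_i^\pm=\inf\{s_\pm(e_i+\psi):\psi\in V_{i-1}\}\in[-\infty,0].
\]
Let $J_i$ be the set of $e_i$-coordinates of elements of $M\cap V_i$. It is an
$R$-submodule of $\cK$ containing $1$. Given nonzero $\beta_i\in J_i$, choose
$\varphi_i\in M\cap V_i$ with $e_i$-coordinate $\beta_i$. The $\varphi_j$ with $j<i$
form a basis of $V_{i-1}$, and $R$ is dense in $\cK$ for each of $v_\pm$. Hence the
infimum of $s_\pm$ on $\varphi_i+\sum_{j<i}R\varphi_j$ is
$v_\pm(\beta_i)+\sigma_i^\pm$. Thus \eqref{eq.minkowski} gives
\begin{equation}\label{eq.degree}
 \sum_{i=0}^{n-1}\bigl(w(\beta_i)+\sigma_i^++\sigma_i^-\bigr)\ge-2\tau n,
 \qquad\beta_i\in J_i\setminus\{0\}.
\end{equation}

\medskip
\noindent\textit{Step 3: a common denominator.}
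Let $q\in R\setminus\{0\}$ be a common denominator of the $c_i$. By
\eqref{eq.recursion}, $J_i\subset R[1/q]$. Let $a/b$ be a nonzero element of $J_i$,
with $a,b$ coprime in $R$. Then $J_i$ contains $b^{-1}(aR+bR)$. By Lemma
\ref{lem.narrow}, it contains $\chi/b$ for some nonzero $\chi\in R$ with $w(\chi)<1$.
Apply \eqref{eq.degree} with $\beta_i=\chi/b$ and with $\beta_j=1$ for $j\ne i$. We
obtain $w(b)\le2\tau n+1$.

Every irreducible factor of $b$ divides $q$ and has positive width. Hence there is an
integer $K$ such that $J_i\subset q^{-K}R$ for all $i$. Removing the coordinates of an
element of $M$ one at a time, from the last, we get
$q^{nK}M\subset\sum_iRe_i$. In particular,
\begin{equation}\label{eq.denominator}
 q^{nK}b_{j,i}\in R\qquad\text{for all }j,i.
\end{equation}

\medskip
\noindent\textit{Step 4: the exponents.}
With all $\beta_i=1$, inequality \eqref{eq.degree} gives $\sigma_i^\pm\ge-2\tau n$. If
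$\varphi=\sum a_ie_i\in V$, then
\[
 v_\pm(a_{n-1})\le s_\pm(\varphi)-\sigma_{n-1}^\pm\le s_\pm(\varphi)+2\tau n.
\]
Subtracting $a_{n-1}e_{n-1}$ and repeating, we find that
$v_\pm(a_i)\le s_\pm(\varphi)+2\tau n^2$ for all $i$. Taking $\varphi=f^{(j)}$ shows
that the $v_\pm(b_{j,i})$ are bounded above. By Lemma \ref{lem.fuchs}, all
$v_\pm(c_i)\le0$.

These inequalities persist under small changes of $\ell$. Indeed, the leading monomial
$ay^\mu$ of a nonzero $c_i$ for $v_\pm$ does not change, and either $\mu=0$ or
$\pm\ell(\mu)<0$. Choose linearly independent injective homomorphisms
$\ell_1,\ldots,\ell_d$ close to $\ell$. Lemma \ref{lem.fuchs} gives
$v_{\pm\ell_l}(b_{j,i})\le0$ for all $j,i,l$. So every exponent $\mu$ of the Laurent
polynomials \eqref{eq.denominator} satisfies
\[
 \pm\ell_l(\mu)\le v_{\pm\ell_l}(q^{nK}),\qquad1\le l\le d.
\]
Only finitely many $\mu\in\Lambda$ satisfy these inequalities. Thus the $b_{j,i}$ span a
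finite-dimensional $F$-space. By \eqref{eq.coordinates}, so do the $f^{(j)}$.
\qed

\subsection{Proof of Theorem \ref{Thm.global}}
\noindent\textit{Step 1: a common denominator in $\cP$.}
Let $q_0\in\cP\setminus\{0\}$ be a common denominator of the $c_i$. Then all
$b_{j,i}\in\cP[1/q_0]$. Let $\mathfrak S$ be the set of height one primes
$\mathfrak p$ of $\cP$ for which the numbers $\ord_{\mathfrak p}b_{j,i}$ are not bounded
below. These primes contain $q_0$, so $\mathfrak S$ is finite. The group $H$ permutes
$\mathfrak S$, since it fixes the $b_{j,i}$.

Let $\mathfrak p\in\mathfrak S$. By Proposition \ref{prop.sector}, the valuation
$\ord_{\mathfrak p}$ cannot be trivial on $F_\nu$. Hence $\mathfrak p$ contains a nonzero
$a\in\cP_\nu$. The torus $T_\nu$ fixes $a$, so it permutes the finitely many height one
primes containing $a$. It therefore fixes $\mathfrak p$.

By Lemma \ref{lem.generation}, $\mathfrak S$ is $G$-stable. If it were nonempty, the
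intersection of its members would be a nonzero proper $G$-stable ideal, contrary to (G2).
Thus $\mathfrak S$ is empty. Since $\cP$ is normal, a suitable power $q$ of $q_0$ satisfies
\[
 qb_{j,i}\in\cP\qquad\text{for all }j,i.
\]

\medskip
\noindent\textit{Step 2: weights of all conjugates.}
The group $G$ acts on operators through their coefficients, and on isomorphism classes of
differential modules by extension of scalars. This action preserves exact sequences. It takes
\[
 N=\cK[\partial]/\cK[\partial]L\qquad\text{to}\qquad
 N^\gamma=\cK[\partial]/\cK[\partial]\gamma(L).
\]
Let $\mathcal C$ be the finite set of isomorphism classes of composition factors of $N$. Since
$H$ fixes $L$, it permutes $\mathcal C$.

By Proposition \ref{prop.sector}, $N$ is a quotient of
$N_\nu=\cK[\partial]/\cK[\partial]L_\nu$. The torus $T_\nu$ fixes $L_\nu$. It therefore permutes
the finitely many classes of composition factors of $N_\nu$, and so fixes each of them. By Lemma
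\ref{lem.generation}, $\mathcal C$ is $G$-stable. Hence, for every $\gamma\in G$ and every $\nu$,
each composition factor of $N^\gamma$ is a composition factor of $N_\nu$.

Fix $\nu$, and let $v=v_\ell$ be the degree function on the quotient field of $R_\nu$ attached to
any injective $\ell$. The coefficients of $L_\nu$ lie in $F_\nu$, so $N_\nu$ is $v$-bounded by Lemma
\ref{lem.fuchs}. By the same lemma, $N^\gamma$ is $v$-bounded and $v(\gamma(b_{j,i}))\le0$.
Consequently
\[
 v(\gamma(qb_{j,i}))\le v(\gamma(q)).
\]
The right-hand side is bounded above independently of $\gamma$, because the orbit of $q$ spans a
finite-dimensional space. Apply this to $\pm\ell_1,\ldots,\pm\ell_d$, with the $\ell_l$ linearly
independent. We conclude that the $T_\nu$-weights of all the elements
\begin{equation}\label{eq.orbit}
 \gamma(qb_{j,i}),\qquad\gamma\in G,\quad j\ge0,\quad0\le i<n,
\end{equation}
lie in one finite set. The family \eqref{eq.orbit} is $G$-stable, so the same holds for every
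conjugate of $T_\nu$.

\medskip
\noindent\textit{Step 3: the dimension.}
Write $G=S_1\cdots S_mH$ as in Lemma \ref{lem.generation}. For $b$ among the $b_{j,i}$, put
\[
 \Phi_b(t_1,\ldots,t_m)=(t_1\cdots t_m)(qb),\qquad t_l\in S_l.
\]
This is a Laurent polynomial on the torus $S_1\times\cdots\times S_m$, with coefficients in $\cP$.
Its exponents in the variable $t_l$ are $S_l$-weights of elements $(t_{l+1}\cdots t_m)(qb)$. By Step
2, the exponents of all the $\Phi_b$ lie in one finite set $E$.

Let $b_1,\ldots,b_s$ be among the $b_{j,i}$, with $s>|E|$. There are $\alpha_1,\ldots,\alpha_s\in\cK$,
not all zero, such that $\sum\alpha_l\Phi_{b_l}=0$. Cancelling $\gamma(q)$, we obtain
\[
 \sum_{l=1}^s\alpha_l\gamma(b_l)=0
\]
for all $\gamma\in S_1\cdots S_m$. Since $H$ fixes the $b_l$, this holds for all $\gamma\in G$. The
vectors $(\gamma(b_1),\ldots,\gamma(b_s))$ thus span a proper $G$-stable subspace of $\cK^s$. Its
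reduced echelon basis is fixed by $G$, so has entries in $k$. The subspace therefore lies in a
hyperplane defined over $k$. Taking $\gamma=1$ shows that $b_1,\ldots,b_s$ are linearly dependent over
$k$.

Hence the $b_{j,i}$ span a $k$-space of dimension at most $|E|$. By \eqref{eq.coordinates}, the
$f^{(j)}$ are linearly dependent over $k$.
\qed

\subsection{Proofs of Theorem \ref{Thm.main} and Corollary \ref{cor.ritt}}\label{Sec.proof.main}
Choose a positive integer $p$ such that $p\rho$ is an integer, and substitute $z=t^p$. The function
$f(t^p)$ satisfies \eqref{eq.growth} with $p\rho$ in place of $\rho$, and an equation with coefficients
in $\cH_{p\rho}$. If it is holonomic, then so is $f$, because algebraic substitutions preserve holonomic
functions. We may therefore assume that $\rho$ is an integer. In Section \ref{Sec.PV}, take a system
that contains the companion systems of pure equations for $A_0,\ldots,A_n$ as direct summands. Then all
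$A_j\in\cK$, and Theorem \ref{Thm.global} proves Theorem \ref{Thm.main}.

Now let $f$ be as in Corollary \ref{cor.ritt}, and let $K$ be the quotient field of $\cH_\rho$. The
algebraic equation for $f$ gives $T(r,f)=O(r^\rho)$. The field $K(f)$ is closed under differentiation and
has finite degree over $K$. Hence $f$ satisfies a linear differential equation over $K$. Clear
denominators and apply Theorem \ref{Thm.main}.
\qed

\subsection{Proof of Theorem \ref{Thm.E}}
We use two published results. By Andr\'e \cite[Section 4]{Andre}, every $E$-function is annihilated by an
operator over $\overline\Q(z)$, called an $E$-operator, with these properties. Its only singularities are
$0$ and $\infty$. It has a basis of solutions that are finite sums of terms $z^\alpha(\log z)^jF(z)$, with
$\alpha\in\Q$ and $F$ an $E$-function. Its exponential parts at infinity are of the form $\lambda z$ with
$\lambda\in\overline\Q$. By Beukers \cite[Proposition 4.1]{Beukers}, if an $E$-function $F$ vanishes at a
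nonzero algebraic number $\xi$, then $F(z)/(z-\xi)$ is an $E$-function. For $\xi=0$ this follows directly
from the definition.

Put $h=f/g$, and suppose that it has $o(r)$ distinct poles in $|z|\le r$. Since $f,g\in\cH_1$, Corollary
\ref{cor.ritt} shows that $h$ is holonomic. It belongs to the Picard--Vessiot field of two $E$-operators
for $f$ and $g$. By (G1), which holds for every rational system, it belongs to their Picard--Vessiot ring.

The Wronskian of an $E$-operator is a constant times $z^\alpha e^{\beta z}$, with $\alpha\in\Q$ and
$\beta\in\overline\Q$. Also, the $E$-functions form a differential ring. Hence, for some nonzero
$P\in\C[z]$,
\[
 Ph=\sum_{\alpha,j}z^\alpha(\log z)^jF_{\alpha,j}(z),
\]
where the sum is finite, $0\le\alpha<1$, and the $F_{\alpha,j}$ are $\C$-linear combinations of
$E$-functions. The functions $z^\alpha(\log z)^j$ are linearly independent over the meromorphic germs at
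$0$. Thus $Ph=F_{0,0}$.

Write $P=\sum\omega_lp_l$ and $F_{0,0}=\sum\omega_lF_l$, where the complex numbers $\omega_l$ are linearly
independent over $\overline\Q$, the $p_l$ lie in $\overline\Q[z]$, and the $F_l$ are $E$-functions. The
Laurent coefficients of $h$ at $0$ are algebraic. Comparing coefficients gives $p_lh=F_l$ for all $l$. Some
$p_l$ is nonzero, which proves the second assertion. If $h$ is entire, Beukers's result allows us to remove
the linear factors of this $p_l$ one at a time. Hence $h$ is an $E$-function.
\qed

\section{An extension to common zeros}
Shapiro \cite{Shapiro} conjectured that two exponential sums with infinitely many common zeros have a common
factor with infinitely many zeros. The second part of Jossen's conjecture predicts a common factor of two
$E$-functions as soon as they share a zero \cite{FR}. We do not prove either statement. For polynomials in
exponentials, asymptotic bounds on common zeros are known; see Guo and Wang \cite{GW}. Our method gives the
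corresponding statement in $\cH_1$, with an exceptional set of density zero.

\begin{theorem}\label{Thm.gcd}
Let $f,g\in\cH_1$ be nonzero. There is an entire holonomic function $D$ such that $f/D$ and $g/D$ are entire
and holonomic, and have $o(r)$ common zeros in $|z|\le r$, counted with multiplicities.
\end{theorem}
\begin{proof}
Take $\rho=1$ and choose the system in Section \ref{Sec.PV} so that $f,g\in\cP$. Since $\cP$ is regular,
\[
 f\cP+g\cP=\mathfrak d\,\mathfrak b,
\]
where $\mathfrak d$ is an invertible ideal and the ideal $\mathfrak b$ lies in no prime of height one. This
factorization is unique, so $\mathfrak d$ is $H$-stable.

\medskip
\noindent\textit{The common factor.}
We use two facts from \cite{FI}. A connected linear algebraic group has finite Picard group. Also, a unit on
a product of two geometrically irreducible varieties is a product of units on the factors (Rosenlicht).

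After a finite extension of $k$, the torsor $\operatorname{Spec}\cP$ becomes isomorphic to $G$. Taking norms
shows that the Picard group of $\cP$ is a torsion group. So $\mathfrak d^m=u\cP$ for some $m\ge1$ and
$u\in\cP$. Let $H^\circ$ be the identity component of $H$. The expression $\gamma(u)/u$ defines a unit on
$H^\circ\times\operatorname{Spec}\cP$, over the algebraic closure of $k$ in $\cK$. It equals $1$ at
$\gamma=1$, so by Rosenlicht's theorem it is a character of $H^\circ$. Replace $u$ by the product of its
images under representatives of $H/H^\circ$, and increase $m$ accordingly. Then $H$ multiplies $u$ by
constants, and $u'/u\in\cM$.

Fix finite sets of generators of $\mathfrak d$ and $\mathfrak b$. Let $\delta(z)$ and $\beta(z)$ be their
least orders of vanishing at $z$. The two identities between ideals involve finitely many elements of $\cP$,
all holomorphic outside some disc. Outside that disc,
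\[
 \min\{\ord_zf,\ord_zg\}=\delta(z)+\beta(z),\qquad\ord_zu=m\delta(z).
\]
Let $P$ be the sum of the principal parts of $u'/(mu)$ at its poles in the disc. There is an entire function
$D$ with
\[
 D'/D=u'/(mu)-P.
\]
It has no zeros in the disc, and $\ord_zD=\delta(z)$ outside. Since $P$ is rational and vanishes at infinity,
$D$ is of exponential type. Thus $D$, $f/D$ and $g/D$ are entire functions of exponential type with logarithmic
derivatives in $\cK$. By Theorem \ref{Thm.global}, they are holonomic. For large $|z|$, the multiplicity of $z$
as a common zero of $f/D$ and $g/D$ is $\beta(z)$.

\medskip
\noindent\textit{The remaining zeros.}
Fix an admissible $\theta$, one of the two half-planes $\Sigma_\nu$, and $\varepsilon>0$. Put
$\ell(\lambda)=\Re(\lambda e^{i\theta_\nu})$. Apply Lemma \ref{lem.narrow} to $\mathfrak bR_\nu$ and clear
denominators. We obtain a nonzero
\[
 \chi=\sum a_\lambda y^\lambda\in\mathfrak b,\qquad a_\lambda\in\cP_\nu,\qquad w_\ell(\chi)<\varepsilon.
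\]
For large $|z|$ we have $\ord_z\chi\ge\beta(z)$.

Write $z=e^{i\theta_\nu}\zeta$ with $\zeta=\xi+i\eta$. Each nonzero $a_\lambda$, divided by a suitable
polynomial, is bounded in a half-plane $\eta\ge\eta_0$. By the Ahlfors--Heins theorem
\cite[Section 16.1]{Hormander}, the functions $r^{-1}\log|a_\lambda(re^{i\theta_\nu}\zeta)|$ tend to a constant
multiple of $\eta$ in $L^1_{\rm loc}$ of the upper half-plane. So the terms of $\chi$ have limits
$\ell(\lambda)\xi+\kappa_\lambda\eta$, with $\kappa_\lambda\in\R$. These linear functions are distinct. Therefore
\[
 r^{-1}\log|\chi(re^{i\theta_\nu}\zeta)|\longrightarrow
 U(\xi,\eta)=\max_\lambda\bigl(\ell(\lambda)\xi+\kappa_\lambda\eta\bigr)
\]
locally in measure. The functions are subharmonic and locally uniformly bounded above, so they converge in
$L^1_{\rm loc}$, and their Riesz measures converge weakly.

The function $U$ is convex and homogeneous of degree one. Hence $\Delta U=(1+\xi^2/\eta^2)U_{\xi\xi}$, and
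$U_{\xi\xi}$ has mass less than $\varepsilon$ on every horizontal line. The Riesz mass of $U$ on
\[
 \{\zeta:\ 1/2\le|\zeta|\le1,\ \pi/6\le\arg\zeta\le5\pi/6\}
\]
is thus at most $4\varepsilon/(2\pi)<\varepsilon$. Summing over dyadic annuli, we find that $\chi$ has at most
$(2\varepsilon+o(1))r$ zeros with $|z|\le r$ and $\pi/6\le\arg z-\theta_\nu\le5\pi/6$. Since $\varepsilon$ is
arbitrary, the sum of $\beta(z)$ over this region is $o(r)$. Two admissible values of $\theta$ that differ by
nearly $\pi/2$ give four such sectors, and these cover all directions.
\end{proof}

\begin{remark}
In particular, if the common zeros of two $E$-functions have positive upper density, then the functions have a
common entire holonomic factor with infinitely many zeros. We do not claim that this factor can be chosen to be an
$E$-function.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Andre} Y. Andr\'e, S\'eries Gevrey de type arithm\'etique, I, \emph{Ann. of Math.} 151 (2000), 705--740.
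\bibitem{Balser} W. Balser, \emph{Formal Power Series and Linear Systems of Meromorphic Ordinary Differential Equations}, Springer, 2000.
\bibitem{BD} C. A. Berenstein and M. A. Dostal, The Ritt theorem in several variables, \emph{Ark. Mat.} 12 (1974), 267--280.
\bibitem{Bergweiler} W. Bergweiler, A question of Gol'dberg and Ostrovskii concerning linear differential equations with coefficients of completely regular growth, arXiv:2206.08650.
\bibitem{Beukers} F. Beukers, A refined version of the Siegel--Shidlovskii theorem, \emph{Ann. of Math.} 163 (2006), 369--379.
\bibitem{Borel} A. Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, 1991.
\bibitem{CZ1} P. Corvaja and U. Zannier, On integral points on surfaces, \emph{Ann. of Math.} 160 (2004), 705--726.
\bibitem{CZ2} P. Corvaja and U. Zannier, A lower bound for the height of a rational function at $S$-unit points, \emph{Monatsh. Math.} 144 (2005), 203--224.
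\bibitem{FR} S. Fischler and T. Rivoal, Zeros of $E$-functions and of exponential polynomials defined over $\overline\Q$, preprint, 2025.
\bibitem{FI} R. Fossum and B. Iversen, On Picard groups of algebraic fibre spaces, \emph{J. Pure Appl. Algebra} 3 (1973), 269--280.
\bibitem{GW} J. Guo and J. T.-Y. Wang, Asymptotic gcd and divisible sequences for entire functions, \emph{Trans. Amer. Math. Soc.} 371 (2019), 6241--6256.
\bibitem{HITW} J. Heittokangas, K. Ishizaki, K. Tohge and Z.-T. Wen, Value distribution of exponential polynomials and their role in the theories of complex differential equations and oscillation theory, arXiv:2202.01574.
\bibitem{Hormander} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators II}, Springer, 1983.
\bibitem{Levin} B. Ja. Levin, \emph{Distribution of Zeros of Entire Functions}, revised ed., Amer. Math. Soc., 1980.
\bibitem{Li} X.-Y. Li, Completely regular growth of solutions to linear differential equations with exponential polynomial coefficients, arXiv:2409.14492.
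\bibitem{LWW} X.-Y. Li, J. Wang and Z.-T. Wen, Representation of finite order solutions to linear differential equations with exponential sum coefficients, arXiv:2412.15613.
\bibitem{MR} J. Martinet and J.-P. Ramis, Elementary acceleration and multisummability I, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 54 (1991), 331--401.
\bibitem{Petrenko} V. P. Petrenko, \emph{Entire Curves} (Russian), Vishcha Shkola, Kharkov, 1984.
\bibitem{PS} M. van der Put and M. F. Singer, \emph{Galois Theory of Linear Differential Equations}, Springer, 2003.
\bibitem{RittAlg} J. F. Ritt, Algebraic combinations of exponentials, \emph{Trans. Amer. Math. Soc.} 31 (1929), 654--679.
\bibitem{RittZeros} J. F. Ritt, On the zeros of exponential polynomials, \emph{Trans. Amer. Math. Soc.} 31 (1929), 680--686.
\bibitem{Shapiro} H. S. Shapiro, The expansion of mean-periodic functions in series of exponentials, \emph{Comm. Pure Appl. Math.} 11 (1958), 1--21.
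\bibitem{Shields} A. Shields, On quotients of exponential polynomials, \emph{Comm. Pure Appl. Math.} 16 (1963), 27--31.
\bibitem{Steinmetz} N. Steinmetz, Exceptional values of solutions of linear differential equations, \emph{Math. Z.} 201 (1989), 317--326.
\end{thebibliography}

\end{document}
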